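\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\G}{\Gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\gb}{\bar g}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K_{\Lambda,\ell}(M_0)}
\newcommand{\ML}{\mathcal L}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\avg}{Avg}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\dist}{dist}
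\DeclareMathOperator{\lev}{Lev}
\DeclareMathOperator{\id}{Id}

\begin{document}

\title[Travel time tomography for K\"ahler metrics]{Rigidity and stability of travel time tomography for K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Michel's boundary rigidity conjecture in the K\"ahler category. In every complex dimension $n\geq2$, a simple K\"ahler manifold is determined up to holomorphic isometry by its boundary distance function and its complex structure at one boundary point. Unless the metric is hyperk\"ahler or locally a product near the boundary, the distances alone determine it among simple K\"ahler metrics. No closeness, curvature or foliation assumption is made, and we construct simple K\"ahler manifolds that have no convex foliation. For a fixed complex structure we obtain global stability estimates. The same argument proves the Burns--Katok marked length spectrum conjecture within each K\"ahler class.
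\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact connected smooth manifold of dimension $m$ with boundary. The \emph{boundary distance function} of a smooth Riemannian metric $g$ on $M$ is
\[
\G_g(\xi,\eta)=\inf\{\len_g(\gamma)\ :\ \gamma \text{ is a curve in $M$ from $\xi$ to $\eta$}\},\qquad \xi,\eta\in\p M.
\]
It records the first arrival times of waves that cross $M$. The \emph{boundary rigidity problem}, or \emph{travel time tomography}, asks: {\it does $\G_g$ determine $g$ up to a diffeomorphism that fixes $\p M$ pointwise?}

Some hypothesis is needed, because shortest paths can avoid an open set. A metric is \emph{simple} if the boundary is strictly convex, no geodesic is trapped, and there are no conjugate points. In that case $M$ is diffeomorphic to a closed ball, each exponential map is a diffeomorphism onto $M$, and every geodesic is minimizing \cite[Section 3.8]{PSU23}. Michel \cite{Mi81} conjectured that the answer is positive for simple metrics, and Pestov and Uhlmann \cite{PU05} proved this for $m=2$.

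For $m\geq3$ the conjecture is open; see \cite{Yi26} for a current account. It is known for real-analytic metrics \cite{LSU03}, for generic pairs of metrics \cite{SU05}, and for metrics close to flat or negatively curved symmetric ones \cite{BI10,BI13,Ru22}. Stefanov, Uhlmann and Vasy \cite{SUV21} proved it under a convex foliation condition, which Lam \cite{La26} and Amar \cite{Am26} have recently shown to be independent of simplicity. The classical case that needs none of these assumptions is that of a fixed conformal class \cite{MR78,Be79,Cr91}. There Tarikere and Zhou \cite{TZ23} obtained global stability estimates in Sobolev norms and applied them to statistical inversion.

In this paper we treat an anisotropic class, that of K\"ahler metrics. From now on $m=2n\geq4$. A \emph{K\"ahler structure} $(g,J)$ on $M$ consists of a complex structure $J$, which realizes $M$ as a smoothly bounded compact domain in a complex manifold, and a $J$-invariant metric $g$ whose form $\omega=g(J\cdot,\cdot)$ is closed. A metric is \emph{K\"ahler} if it belongs to such a pair. We abbreviate $\G_{g_j}$ to $\G_j$.

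\subsection{Uniqueness and stability for the boundary problem}

Given metrics $g_1,g_2$ with inward unit normals $\nu_1,\nu_2$, let $P$ be the automorphism of $TM|_{\p M}$ that is the identity on $T\p M$ and sends $\nu_1$ to $\nu_2$. Our main result is the following.

\begin{Theorem}\label{main}
Let $(g_1,J_1)$ and $(g_2,J_2)$ be simple K\"ahler structures on $M$ with $\G_1=\G_2$. Suppose that $PJ_1=J_2P$ at one point of $\p M$. Then there is a diffeomorphism $F:M\to M$ such that
\[
F|_{\p M}=\id,\qquad F^*g_2=g_1,\qquad F^*J_2=J_1.
\]
\end{Theorem}

The condition at one point is necessary for this conclusion, since $dF=P$ along $\p M$. It is not automatic, as the Euclidean ball shows. If only the metric is to be recovered, it can almost always be dropped. We call a metric \emph{locally a product} on an open set $U$ if $TU$ is the sum of two nonzero parallel subbundles. We call it \emph{hyperk\"ahler} on $U$ if $TU$ carries two anticommuting parallel orthogonal complex structures.

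\begin{Corollary}\label{riem}
Let $g_1,g_2$ be simple K\"ahler metrics on $M$, possibly for different complex structures, with $\G_1=\G_2$. Suppose that there is no neighborhood of $\p M$ on which $g_1$ is hyperk\"ahler or locally a product. Then $g_1=F^*g_2$ for a diffeomorphism $F$ that fixes $\p M$ pointwise.
\end{Corollary}

The hypothesis on $g_1$ holds as soon as its curvature operator is injective on real $(1,1)$-forms at a single boundary point. This is an open and dense condition (Remark \ref{generic}).

When the complex structure is fixed there is no gauge, and we can estimate the difference of the metrics. If $g$ is a metric and $k$ is a nonnegative symmetric $2$-tensor, write $k=g(B\cdot,B\cdot)$ with $B$ nonnegative and $g$-self-adjoint, and put
\begin{equation}\label{Ddef}
\D(g,k)=\frac1{\vol_g(M)}\int_M\|B-\id\|_{op}^2\,d\vol_g .
\end{equation}
Our first estimate is one-sided, and its constant depends only on the dimension.

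\begin{Theorem}\label{holder}
Let $g_1,g_2$ be K\"ahler metrics for the same complex structure that induce the same metric on $\p M$, and let $g_1$ be simple. If $\G_2\geq(1-\ve)\G_1$ for some $\ve\geq0$, then
\[
\D(g_1,g_2)\leq18\,n(n+1)\,\ve .
\]
In particular, $\G_2\geq\G_1$ implies $g_2=g_1$.
\end{Theorem}

A Lipschitz estimate holds under a priori bounds of the kind introduced in \cite{TZ23}.

\begin{Definition}\label{class}
Fix a simple K\"ahler structure $(\gb,J)$, a compact set $M_0$ in the interior of $M$, and numbers $\Lambda>1$, $\ell>0$. Let $\K$ be the set of simple metrics $g$, K\"ahler for $J$, such that:
\begin{enumerate}[(i)]
\item $g=\gb$ on $M\setminus M_0$, and $\Lambda^{-2}\gb\leq g\leq\Lambda^2\gb$ on $M$;
\item $|D_v\exp_\xi(w)|_g\geq\ell|w|_g$ for all $\xi\in\p M$, all $v$ in the domain of the exponential map $\exp_\xi$ of $g$, and all $w\in T_\xi M$.
\end{enumerate}
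\end{Definition}

Every simple metric that is K\"ahler for $J$ and equals $\gb$ outside $M_0$ lies in one of these classes.

\begin{Theorem}\label{lip}
There is a constant $C=C(M,M_0,\gb,\Lambda,\ell)$ such that for all $g_1,g_2\in\K$,
\[
\|g_1-g_2\|_{L^2(M)}\leq C\,\|d_\xi(\G_1-\G_2)\|_{L^2(\p M\times\p M)} .
\]
\end{Theorem}

Here the norms are those of $\gb$, and $d_\xi$ is the exterior derivative in the first variable.

These results are not consequences of the global theorems of \cite{SUV21}. Following \cite{Am26}, a \emph{convex foliation} is a smooth function $h:M\to[0,\infty)$ with $h^{-1}(0)=\p M$, together with a number $T>0$, satisfying two conditions. First, on $\{h<T\}$ we have $dh\neq0$, and $\hess h$ is negative definite on $\ker dh$. Second, $\{h\geq T\}$ has empty interior.

\begin{Proposition}\label{example}
Every simple Riemannian manifold of dimension $n\geq2$ is isometric to a totally geodesic Lagrangian submanifold of a simple K\"ahler manifold of complex dimension $n$. Moreover, there is a simple K\"ahler manifold of complex dimension $5$ that has neither a strictly convex function nor a convex foliation.
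\end{Proposition}

\subsection{The marked length spectrum problem}

On a closed manifold, the counterpart of $\G_g$ is the \emph{marked length spectrum} $\ML_g$. It assigns to each nontrivial free homotopy class the least length of a loop in that class. Burns and Katok \cite{BK85} conjectured that $\ML_g$ determines a negatively curved metric up to isometry. This is known in a conformal class \cite{Ka82}, for surfaces \cite{Ot90,Cr90}, when one metric is locally symmetric \cite{BCG95,Ha99}, and for nearby metrics \cite{GL19}. Quantitative results near locally symmetric spectra are in \cite{Bu22}, and a recent account is in \cite{Hu26}.

\begin{Theorem}\label{mls}
Let $g_1,g_2$ be K\"ahler metrics on a closed connected complex manifold of complex dimension $n$, and let $g_1$ have negative sectional curvature.
\begin{enumerate}[(i)]
\item If $[\omega_1]=[\omega_2]$ and $\ML_{g_2}\geq(1-\ve)\ML_{g_1}$ for some $\ve\geq0$, then $\D(g_1,g_2)\leq18\,n(n+1)\,\ve$.
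\item If $g_2$ is also negatively curved, the classes $[\omega_1]$ and $[\omega_2]$ are proportional, and $\ML_{g_1}=\ML_{g_2}$, then $g_1=g_2$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{ball}
Let $X$ be a compact smooth quotient of the unit ball of $\C^n$, $n\geq2$, with $h^{1,1}(X)=1$; for example, a fake projective plane. Let $g_1,g_2$ be negatively curved metrics on the underlying smooth manifold, each K\"ahler for some complex structure. If $\ML_{g_1}=\ML_{g_2}$, then $g_1=F^*g_2$ for a diffeomorphism $F$ homotopic to the identity.
\end{Corollary}

Both metrics are assumed to be K\"ahler throughout. We do not prove either conjecture for an arbitrary second metric. We also leave open the two cases excluded from Corollary \ref{riem} when nothing is known about $J_2$, and the case of non-proportional classes in Theorem \ref{mls}.

Our starting point is the mechanism behind the estimates of \cite{TZ23}. One bounds $\G_2$ by the $g_2$-length of a $g_1$-geodesic and integrates over the geodesics. The inverse estimate then comes from a quadratic boundary integral due to Beylkin \cite{Be79}, which is controlled by a bound on the mixed derivatives of $\G$. Averaging lengths against the Liouville measure goes back to Katok \cite{Ka82} and Croke \cite{Cr91}. For metrics that are not conformal, it gives a lower bound for the energy of a map, as in Croke--Fathi \cite{CF90} and Croke--Dairbekov--Sharafutdinov \cite{CDS00}. In general there is no matching upper bound.

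We obtain the upper bound from Lichnerowicz's observation \cite{Li70} that the energy of a holomorphic map between K\"ahler manifolds is a cohomological quantity, and we construct the holomorphic map from the boundary distances. The order of the steps, first the complex structure and then the metric, is that of \cite{PU05}. Rigidity of certain K\"ahler manifolds is also studied in Cao's paper on the marked length spectrum \cite{Ca95}, whose full text we have not been able to compare with Theorem \ref{mls}.

\bigskip

Section \ref{s2} contains the comparison inequality and the two stability estimates. In Section \ref{s3} we prove Theorem \ref{main}, Corollary \ref{riem} and Proposition \ref{example}. Section \ref{s4} treats closed manifolds.

\section{Comparison and stability estimates}\label{s2}

\subsection{The comparison inequality}

Let $(g,J)$ be a K\"ahler structure with unit sphere bundle $SM$. We write $\avg_{S_xM}$ and $\avg_{SM}$ for averages with respect to the round and the Liouville measure. Let $k$ be a smooth, nonnegative, $J$-invariant symmetric $2$-tensor. Put $|v|_k=k(v,v)^{1/2}$ and $\kappa=k(J\cdot,\cdot)$. The first lemma also holds when $\p M$ is empty.

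\begin{Lemma}\label{algebra}
We have
\begin{equation}\label{basic}
\frac{\D(g,k)}{9n(n+1)}\leq\avg_{SM}(|v|_k-1)^2=\frac{\int_M(\kappa-\omega)\wedge\omega^{n-1}}{\int_M\omega^n}+2\bigl(1-\avg_{SM}|v|_k\bigr).
\end{equation}
\end{Lemma}

\begin{proof}
Fix $x\in M$. The operator $B$ in \eqref{Ddef} commutes with $J$. So there are unitary coordinates $v_1,\dots,v_n$ on $T_xM$ in which $|v|_k^2=\sum b_j^2|v_j|^2$, where $b_j\geq0$ are the eigenvalues of $B$. Hence
\[
\avg_{S_xM}|v|_k^2=\frac1n\sum_jb_j^2=\frac{\kappa\wedge\omega^{n-1}}{\omega^n}.
\]
Since $d\vol_g=\omega^n/n!$ and $(s-1)^2=(s^2-1)+2(1-s)$, this proves the equality in \eqref{basic}.

For the inequality, put $a_j=b_j^2-1$ and $b=\max b_j$. The average of $|v_i|^2|v_j|^2$ over the sphere is $(1+\delta_{ij})/(n(n+1))$. As $|v|_k\leq b$, we get
\[
\avg_{S_xM}(|v|_k-1)^2\geq\frac{\avg_{S_xM}(|v|_k^2-1)^2}{(1+b)^2}=\frac{(\sum a_j)^2+\sum a_j^2}{n(n+1)(1+b)^2}\geq\frac{\max a_j^2}{n(n+1)(1+b)^2}.
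\]
If $b\leq2$, then $\max|a_j|\geq\max|b_j-1|=\|B-\id\|_{op}$ and $1+b\leq3$. If $b>2$, then $\|B-\id\|_{op}=b-1$ and $\max|a_j|=b^2-1$. In both cases $\max|a_j|/(1+b)\geq\|B-\id\|_{op}/3$. It remains to integrate over $M$.
\end{proof}

Now let $g$ be simple, and let $\p_+SM$ be the set of inward unit vectors at $\p M$. For $(\xi,v)\in\p_+SM$, let $\gamma_{\xi,v}$ be the maximal geodesic with these initial data, $\tau(\xi,v)$ its length, and $\eta(\xi,v)$ its exit point. Put $d\mu=\langle v,\nu\rangle\,dv\,d\xi$. Santal\'o's formula \cite[Chapter 3]{PSU23} states that for continuous $u$,
\begin{equation}\label{santalo}
\vol(SM)\avg_{SM}u=\int_{\p_+SM}\int_0^{\tau(\xi,v)}u(\dot\gamma_{\xi,v}(t))\,dt\,d\mu .
\end{equation}

\begin{Proposition}\label{key}
Let $g$ be simple. Suppose that $\kappa$ is closed, and that $\kappa$ and $\omega$ have the same pullback to $\p M$. Then
\[
\D(g,k)\leq\frac{18\,n(n+1)}{\vol(SM)}\int_{\p_+SM}\bigl(\tau(\xi,v)-\len_k(\gamma_{\xi,v})\bigr)\,d\mu .
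\]
\end{Proposition}

\begin{proof}
Since $M$ is a ball, $\omega=d\alpha$ for a smooth $1$-form $\alpha$. Since $n\geq2$, Stokes' theorem gives
\[
\int_M(\kappa-\omega)\wedge\omega^{n-1}=\int_{\p M}(\kappa-\omega)\wedge\alpha\wedge\omega^{n-2}=0 .
\]
Now apply \eqref{basic}, and then \eqref{santalo} with $u=1-|v|_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
The space $H=T\p M\cap JT\p M$ is a hyperplane in $T\p M$. For $V\in H$ and $W\in T\p M$ we have $\omega_j(V,W)=g_j(JV,W)$, and the right side involves only the induced metric. A $2$-form is determined by its values when the first argument lies in a hyperplane. Hence $\omega_1$ and $\omega_2$ have the same pullback to $\p M$.

Apply Proposition \ref{key} with $g=g_1$ and $k=g_2$. If $\eta=\eta(\xi,v)$, then $\tau(\xi,v)=\G_1(\xi,\eta)$ and $\len_{g_2}(\gamma_{\xi,v})\geq\G_2(\xi,\eta)$. Therefore
\begin{equation}\label{onesided}
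\vol(SM)\,\D(g_1,g_2)\leq18\,n(n+1)\int_{\p_+SM}(\G_1-\G_2)(\xi,\eta(\xi,v))\,d\mu ,
\end{equation}
where $SM$, $\eta$ and $\mu$ belong to $g_1$. The integrand is at most $\ve\tau$, and $\int\tau\,d\mu=\vol(SM)$ by \eqref{santalo}.
\end{proof}

\subsection{Lipschitz stability}

We add \eqref{onesided} to the same inequality with the metrics exchanged. This produces the boundary integral of \cite{Be79}, which we estimate as in \cite{TZ23}. Let $Y$ be the complement of the diagonal in $\p M\times\p M$. It is connected, because $\p M$ is a sphere.

\begin{Lemma}\label{theta}
Let $g\in\K$, and consider the closed $2$-form $\Theta=d(d_\xi\G_g)$ on $Y$. Then $\Theta^{m-1}$ vanishes nowhere, and the image of $\mu$ under $(\xi,v)\mapsto(\xi,\eta(\xi,v))$ is $|\Theta^{m-1}|/(m-1)!$. Moreover, $|\Theta|_{\gb}\leq C_m(1+\ell^{-1})/\G_g$.
\end{Lemma}

\begin{proof}
Let $v$ be the initial unit vector of the geodesic from $\xi$ to $\eta$. By the first variation formula, $-d_\xi\G_g$ is the restriction of $\langle v,\cdot\rangle$ to $T_\xi\p M$. By simplicity, $(\xi,\eta)\mapsto(\xi,-d_\xi\G_g)$ is therefore a diffeomorphism of $Y$ onto the open unit ball bundle of $T^*\p M$. It pulls the canonical symplectic form back to $\pm\Theta$. The projection of the inward hemisphere onto the unit ball has Jacobian $\langle v,\nu\rangle$, so $\mu$ corresponds to the symplectic volume. This proves the first two statements.

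For $a\in T_\xi\p M$ we have $\G_g\,\p_a\G_g=-\langle\exp_\xi^{-1}\eta,a\rangle$. Differentiating in a direction $b\in T_\eta\p M$ gives
\[
\G_g\,\p_b\p_a\G_g=-\p_a\G_g\,\p_b\G_g-\langle(D\exp_\xi)^{-1}b,a\rangle .
\]
The right side is at most $(1+\ell^{-1})|a||b|$ in absolute value. These mixed derivatives are the only nonzero components of $\Theta$, and $g=\gb$ along $\p M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lip}]
Put $f=\G_1-\G_2$ and $\delta=\dist_{\gb}(M_0,\p M)>0$. A curve that starts on $\p M$ and meets $M_0$ has length at least $\delta$ for each of $\gb,g_1,g_2$. So if one of $\G_{\gb},\G_1,\G_2$ is less than $\delta$ at $(\xi,\eta)$, then all three agree there. It follows that $f$ is smooth with compact support in $Y$, and that $\G_1,\G_2\geq\delta$ on its support.

Let $\Theta_1,\Theta_2$ be the forms of Lemma \ref{theta}. They agree near the diagonal, and $Y$ is connected. Hence $\Theta_1^{m-1}$ and $\Theta_2^{m-1}$ define the same orientation of $Y$, which we use below. By \eqref{onesided} and Definition \ref{class}(i), there is $c=c(n,\Lambda)>0$ with
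\[
c\,\|g_1-g_2\|_{L^2(M)}^2\leq\int_Yf\,\Theta_1^{m-1}.
\]
Exchanging the metrics in \eqref{onesided} gives $0\leq-\int_Yf\,\Theta_2^{m-1}$.

The form $\Xi=\sum_{a+b=m-2}\Theta_1^a\wedge\Theta_2^b$ is closed, and $\Theta_1^{m-1}-\Theta_2^{m-1}=d(d_\xi f)\wedge\Xi$. Adding the two inequalities and integrating by parts, we obtain
\[
c\,\|g_1-g_2\|_{L^2(M)}^2\leq\int_Yf\,d(d_\xi f)\wedge\Xi=-\int_Yd_\eta f\wedge d_\xi f\wedge\Xi .
\]
On the support of $f$, Lemma \ref{theta} gives $|\Xi|_{\gb}\leq C_m'\bigl((1+\ell^{-1})/\delta\bigr)^{m-2}$. Since $f$ is symmetric, $\|d_\eta f\|_{L^2}=\|d_\xi f\|_{L^2}$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Boundary rigidity}\label{s3}

\subsection{Recovering the complex structure}

The first lemma is a special case of the boundary determination results of \cite{Mi81,LSU03}. We include the short proof.

\begin{Lemma}\label{bdry}
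Let $g_1,g_2$ be simple metrics with $\G_1=\G_2$. Then $P$ is an isometry from $(TM|_{\p M},g_1)$ to $(TM|_{\p M},g_2)$, and it intertwines the Levi-Civita connections along $\p M$.
\end{Lemma}

\begin{proof}
For a smooth curve $\sigma$ in $\p M$, we have $\G_j(\sigma(0),\sigma(t))/t\to|\dot\sigma(0)|_{g_j}$ as $t\downarrow0$. So the induced metrics agree, and $P$ is an isometry.

Now let $\sigma$ be a unit speed geodesic of $\p M$ with $\dot\sigma(0)=e$. In $g_j$-normal coordinates at $\sigma(0)$, we have $\sigma(t)=te+t^2a/2+t^3b/6+O(t^4)$. Here $a=\II_j(e,e)\nu_j$, where $\II_j$ is the second fundamental form, and the unit speed condition gives $\langle b,e\rangle=-|a|^2$. Hence
\[
\G_j(\sigma(0),\sigma(t))=|\sigma(t)|=t-\tfrac1{24}\II_j(e,e)^2\,t^3+O(t^4).
\]
Both second fundamental forms are positive, so $\II_1=\II_2$. By the Gauss and Weingarten formulas, the induced metric and $\II_j$ determine the connection on $T\p M\oplus\R\nu_j$.
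\end{proof}

The \emph{CR structure} induced by $J$ on $\p M$ is the bundle $T\p M\cap JT\p M$ together with the restriction of $J$ to it. We use three classical results on complex manifolds of dimension at least two.
\begin{enumerate}[(A)]
\item A relatively compact strictly pseudoconvex domain that contains no compact analytic subset of positive dimension is Stein (Grauert \cite{Gr58}).
\item A Stein manifold is biholomorphic to a closed submanifold of some $\C^N$, and such a submanifold is the common zero set of a family of entire functions \cite[Chapters V and VII]{Ho90}.
\item Every smooth CR function on the connected smooth boundary of a relatively compact strictly pseudoconvex domain extends to a function that is holomorphic in the domain and smooth on its closure (Kohn--Rossi \cite{KR65}).
\end{enumerate}

\begin{Lemma}\label{extend}
Let $(g_1,J_1)$ and $(g_2,J_2)$ be simple K\"ahler structures that induce the same CR structure on $\p M$. Then there is a smooth map $F:M\to M$ with $F|_{\p M}=\id$ and $dF\circ J_1=J_2\circ dF$.
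\end{Lemma}

\begin{proof}
First let $(g,J)$ be either of the two structures. By strict convexity, the function $r=e^{-\dist_g(\cdot,\p M)}-1$ has positive definite Hessian along $\p M$. Since $g$ is K\"ahler, the Levi form of $r$ is a positive multiple of $\hess r(V,V)+\hess r(JV,JV)$. So $r$ is strictly plurisubharmonic near $\p M$, and $\p M$ is strictly pseudoconvex.

Now take $(g,J)=(g_2,J_2)$, and extend $r$ smoothly into the ambient complex manifold. For small $\delta>0$, it is strictly plurisubharmonic and has no critical points on a two-sided collar $\{|r|<2\delta\}$. Then $M'=M\cup\{0\leq r<\delta\}$ is a relatively compact strictly pseudoconvex domain. Put $\psi=\max(r,-\delta)$ on the collar and $\psi=-\delta$ on the rest of $M$. This function is continuous and plurisubharmonic on $M'$, and $M=\{\psi\leq0\}$.

Suppose that $A\subset M'$ is a compact irreducible analytic set of dimension $d>0$. By the maximum principle, $\psi$ is constant on $A$. The constant is $-\delta$, because $r$ is strictly plurisubharmonic. So $A$ lies in the interior of $M$, and $\int_A\omega_2^d>0$. This contradicts Stokes' theorem for analytic sets, since $\omega_2$ is exact. By (A) and (B), there is a proper holomorphic embedding $\iota:M'\to\C^N$.

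The components of $\iota|_{\p M}$ are CR functions for $J_2$, hence for $J_1$. By (C), they extend to a smooth $J_1$-holomorphic map $\Phi:M\to\C^N$. If an entire function $E$ vanishes on $\iota(M')$, then $E\circ\Phi$ vanishes on $\p M$, and hence on $M$ by the maximum principle. By (B), $\Phi(M)\subset\iota(M')$. So $F=\iota^{-1}\circ\Phi$ is a smooth holomorphic map from $(M,J_1)$ to $M'$ that is the identity on $\p M$. Finally, $\psi\circ F$ is plurisubharmonic and vanishes on $\p M$. Hence $\psi\circ F\leq0$, that is, $F(M)\subset M$.
\end{proof}

\subsection{Recovering the metric}

\begin{proof}[Proof of Theorem \ref{main}]
Each $J_j$ is parallel for $g_j$. By Lemma \ref{bdry}, $P^{-1}J_2P-J_1$ is a parallel section over the connected manifold $\p M$. It vanishes at one point, and therefore everywhere. Since $P$ is an isometry that is the identity on $T\p M$, the two CR structures coincide, and $\omega_1,\omega_2$ have the same pullback to $\p M$.

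Let $F$ be the map of Lemma \ref{extend}, and put $k=F^*g_2$. This tensor is nonnegative and $J_1$-invariant. Its form $\kappa=F^*\omega_2$ is closed and has the same pullback to $\p M$ as $\omega_1$. If $\gamma$ is a $g_1$-geodesic from $\xi\in\p M$ to $\eta\in\p M$, then $F\circ\gamma$ is a curve in $M$ with the same endpoints. Hence
\[
\len_k(\gamma)=\len_{g_2}(F\circ\gamma)\geq\G_2(\xi,\eta)=\G_1(\xi,\eta)=\len_{g_1}(\gamma).
\]
Proposition \ref{key} now gives $\D(g_1,k)=0$, that is, $F^*g_2=g_1$.

In particular, $dF$ is invertible everywhere, so $F$ maps interior points to interior points. Thus $F$ is a local diffeomorphism of compact manifolds with boundary, and hence a covering. Each boundary point has exactly one preimage, so $F$ is a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{riem}]
Let $g_j$ be K\"ahler for $J_j$. We use the local theorem \cite[Theorem 1.1(ii)]{SUV21}. It states that in dimension at least three, two metrics with strictly convex boundary and the same boundary distance function satisfy $g_1=\chi^*g_2$ on a neighborhood $U$ of $\p M$, where $\chi$ is a diffeomorphism onto its image that fixes $\p M$. We may take $U$ connected. Along $\p M$ we have $d\chi=P$.

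On $U$, both $J_1$ and $J'=\chi^*J_2$ are $g_1$-parallel orthogonal complex structures. The endomorphism $J_1J'+J'J_1$ is symmetric and parallel. Since $g_1$ is not locally a product on $U$, it equals $-2a\id$ for a constant $a$. Then $I=J'-aJ_1$ is parallel and skew-symmetric, anticommutes with $J_1$, and satisfies $I^2=-(1-a^2)\id$. If $I\neq0$, then $I/\sqrt{1-a^2}$ makes $g_1$ hyperk\"ahler on $U$, which is excluded. Hence $J'=\pm J_1$, and Theorem \ref{main} applies to $(g_1,J_1)$ and $(g_2,\pm J_2)$.
\end{proof}

\begin{remark}\label{generic}
Suppose that the curvature operator of $g_1$ at $p\in\p M$ is injective on real $(1,1)$-forms. Then the endomorphisms $R_p(V,W)$ span $\mathfrak u(n)$. A parallel endomorphism commutes with all of them, so at $p$ it is a linear combination of $\id$ and $J_1$. The hypothesis of Corollary \ref{riem} follows.

The injectivity condition is clearly open. To see that it is dense, take holomorphic coordinates centered at $p$ and unitary there, and add $t|z|^4$ times a cutoff to the local potential. This adds $tR_0$ to the curvature at $p$, where $R_0$ has nonzero constant holomorphic sectional curvature and is therefore invertible on $(1,1)$-forms. So the condition holds for all small $t\neq0$. Small perturbations of simple metrics are simple.
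\end{remark}

\subsection{Simple K\"ahler manifolds without convex foliations}

For a real function $\varphi$ on an open subset of $\C^n$, let
\[
\lev\varphi(V,V)=\tfrac12\bigl(D^2\varphi(V,V)+D^2\varphi(JV,JV)\bigr).
\]
This tensor is $J$-invariant, and its $2$-form is closed.

\begin{Lemma}\label{curv}
Let $G$ be a metric, and suppose that $\varphi$ and its derivatives of order at most three vanish on a submanifold $S$. Replacing $G$ by $G+\lev\varphi$ does not change the $1$-jet of the metric along $S$. For $p\in S$, $v\in T_pS$ and any $w$, it changes $\langle R(w,v)v,w\rangle$ by $-\frac14D^4\varphi_p(w,w,Jv,Jv)$.
\end{Lemma}

\begin{proof}
The tensor $E=\lev\varphi$ vanishes on $S$ together with its first derivatives. By the coordinate formula for the curvature, the change is
\[
-\tfrac12\bigl(\p_w^2E(v,v)+\p_v^2E(w,w)-2\,\p_v\p_wE(v,w)\bigr).
\]
Since $D^4\varphi_p(v,\cdot,\cdot,\cdot)=0$, only the stated term remains.
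\end{proof}

\begin{proof}[Proof of Proposition \ref{example}]
Let $(N,g)$ be simple. Identify $N$ with a closed ball in $\R^n$, and extend $g$ to an open neighborhood $\Sigma\subset\R^n$. Choose a defining function $\rho$ with $N=\{\rho\leq0\}$ and $\hess_g\rho>0$ along $\p N$. Then choose $A>0$ so large that
\begin{equation}\label{A}
\hess_g\rho-A\rho\,g>0\quad\text{on }N .
\end{equation}

\emph{Step 1: the metric.} On $\Sigma+i\R^n\subset\C^n$, put
\[
G=\lev\bigl(|y|_x^2+K|y|_x^4\bigr),\qquad |y|_x^2=g_{jk}(x)y^jy^k .
\]
Along $\Sigma=\{y=0\}$ we have $G=g\oplus g$. So $G$ is a K\"ahler metric near $\Sigma$, it induces $g$ on $\Sigma$, and $\Sigma$ is Lagrangian. Complex conjugation is an isometry, so $\Sigma$ is totally geodesic.

Let $v$ be tangent and $w$ normal to $\Sigma$. By Lemma \ref{curv}, the quartic term changes $\langle R(w,v)v,w\rangle$ by $-K(2|v|^2|w|^2+4\langle Jv,w\rangle^2)$. We fix $K$ so large that, at all points of $N$,
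\begin{equation}\label{neg}
\langle R(w,v)v,w\rangle\leq-A|v|^2|w|^2 .
\end{equation}

\emph{Step 2: a strictly convex domain.} In a tubular neighborhood of $N$, let $\pi$ be the nearest point projection to $\Sigma$, and let $u=\frac12\dist_G(\cdot,\Sigma)^2$. For small $\ve>0$, put
\[
f_\ve=\rho\circ\pi+\ve^{-2}u,\qquad M_\ve=\{f_\ve\leq0\}.
\]
This is a compact connected domain that meets $\Sigma$ in $N$. Its boundary is smooth, because $f_\ve$ has a nonzero radial derivative off $\Sigma$ and $d\rho\neq0$ on $\p N$.

Follow a normal geodesic $\gamma(t)=\exp_x(tw)$, with $x\in N$ and $|w|=1$, in a parallel frame. Write $V=V'+V''$ for the splitting into the parts tangent and normal to $\Sigma$ at $x$, and let $\Pi V=V''$. Differentiating $|\nabla u|^2=2u$ twice shows that $Q=\hess u$ satisfies
\[
t\dot Q+Q^2+t^2R(\cdot,\dot\gamma)\dot\gamma=Q,\qquad Q(0)=\Pi .
\]
Expand $Q=\Pi+tQ_1+t^2Q_2+O(t^3)$. The terms of order $t$ give $\Pi Q_1+Q_1\Pi=0$, so only the tangential block of $Q_1$ can be nonzero. That block is the second fundamental form of $\Sigma$ up to sign, so $Q_1=0$. The terms of order $t^2$ then show that $Q_2$ and $-R(\cdot,w)w$ have the same tangential block. By \eqref{neg}, for small $t$,
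\[
\hess u(V,V)\geq|V''|^2+At^2|V'|^2-Ct^2|V''||V|-Ct^3|V|^2\geq\tfrac12|V''|^2+Au|V'|^2 .
\]
Since $\Sigma$ is totally geodesic, we also have
\[
\hess(\rho\circ\pi)(V,V)\geq\hess_g\rho(V',V')-C|V''||V|-Ct|V|^2 .
\]
On $\p M_\ve$ we have $u=-\ve^2\rho(x)$ and $t=O(\ve)$. Hence
\[
\hess f_\ve(V,V)\geq(\hess_g\rho-A\rho\,g)(V',V')+\frac{|V''|^2}{2\ve^2}-C|V''||V|-C\ve|V|^2 .
\]
By \eqref{A}, this is positive definite for small $\ve$. So $\p M_\ve$ is strictly convex.

\emph{Step 3: simplicity.} Let $T_0$ exceed the length of every geodesic of $N$. Suppose that $M_\ve$ is not simple for a sequence $\ve\to0$. Then each of these domains contains a geodesic segment that either has length $T_0$, or has smaller length and conjugate endpoints. The lengths are bounded away from zero, since the curvature is bounded. A subsequence converges to a nontrivial geodesic segment in $\bigcap_\ve M_\ve=N$. Its length is less than $T_0$, so its endpoints are conjugate for $G$.

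Along this segment the Jacobi equation splits into parts tangent and normal to $\Sigma$. The tangential part has no nonzero solution vanishing at both ends, because $N$ is simple. The same holds for the normal part by \eqref{neg}. This is a contradiction. So $M=M_\ve$ is simple for small $\ve$, and the first assertion is proved.

\emph{Step 4: the example.} By \cite[Theorem 1.1]{La26}, there is a simple $5$-dimensional manifold $N$ whose interior contains a closed embedded minimal surface $S$. Then $S$ is also minimal in $M$. It is not totally geodesic, since $M$ is nontrapping. Choose $p\in S$ and $v\in T_pS$ with $w_0=\II_S(v,v)\neq0$. Let $W$ be the normal space of $S$ in $M$ at $p$, and let $Z$ be the compression of $R(\cdot,v)v$ to $W$. We have $Jv\in W$, because $N$ is Lagrangian.

Every quadratic form on $W$ is the second derivative, in the direction $Jv$, of a quartic form on $W$. Let $Z'$ be a symmetric operator on $W$. By Lemma \ref{curv}, there is a function $\varphi$ supported near $p$ such that $G+t\lev\varphi$ has the same $1$-jet as $G$ along $S$ and has $Z+tZ'$ in place of $Z$. Choose $Z'$ for which $w_0$ is a cyclic vector. The determinant of the vectors $(Z+tZ')^jw_0$, $0\leq j<\dim W$, is then a nonzero polynomial in $t$. After a small perturbation, we may therefore assume that $M$ is simple and K\"ahler, that $S$ is minimal, and that $w_0$ is cyclic for $Z$.

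A strictly convex function on $M$ would be strictly subharmonic on $S$, which is impossible. Suppose that $(h,T)$ is a convex foliation, and let $\mathcal C=\{h\geq T\}$. At a minimum of $h|_S$ with value less than $T$, we would have $TS\subset\ker dh$ and $\Delta_Sh<0$. Hence $S\subset\mathcal C$. The same argument along a geodesic shows that $\mathcal C$ contains the geodesic joining any two of its points. By the structure theorem for closed convex sets \cite[Theorem 1.6]{CG72}, the relative interior $\mathcal C^\circ$ is a totally geodesic submanifold that is dense in $\mathcal C$.

Take $p_i\in\mathcal C^\circ$ with $p_i\to p$ such that $T_{p_i}\mathcal C^\circ$ converges to a subspace $\mathcal V\subset T_pM$. Then $R(\mathcal V,\mathcal V)\mathcal V\subset\mathcal V$. By convexity, $\exp_{p_i}^{-1}(\mathcal C)\subset T_{p_i}\mathcal C^\circ$, and in the limit $\exp_p^{-1}(S)\subset\mathcal V$. Thus $\mathcal V$ contains $T_pS$ and $w_0$, and $\mathcal V\cap W$ is invariant under $Z$. Since $w_0$ is cyclic, $\mathcal V=T_pM$. So $\mathcal C^\circ$ is open in $M$, which contradicts the definition of a convex foliation.
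\end{proof}

A further perturbation near a boundary point, as in Remark \ref{generic}, makes this example satisfy the hypothesis of Corollary \ref{riem}.

\section{Marked length spectrum rigidity}\label{s4}

On a closed manifold, equidistribution of closed geodesics replaces Santal\'o's formula, as in \cite{Ka82}.

\begin{proof}[Proof of Theorem \ref{mls}]
Let $X$ be the manifold and $SX$ the unit sphere bundle of $g_1$. Suppose that $[\omega_2]=\lambda[\omega_1]$ and $\ML_{g_2}\geq(1-\ve)\ML_{g_1}$. Then $\lambda>0$, because $\int_X\omega_2\wedge\omega_1^{n-1}>0$.

For the geodesic flow of a closed negatively curved manifold, the invariant probability measures carried by single closed orbits are weakly dense among all invariant probability measures \cite{Si72}. Choose closed $g_1$-geodesics $\gamma_i$ whose measures converge to the normalized Liouville measure. Each $\gamma_i$ minimizes $g_1$-length in its free homotopy class $c_i$, which is nontrivial. Therefore
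\[
\avg_{SX}|v|_{g_2}=\lim_{i\to\infty}\frac{\len_{g_2}(\gamma_i)}{\len_{g_1}(\gamma_i)}\geq\inf_i\frac{\ML_{g_2}(c_i)}{\ML_{g_1}(c_i)}\geq1-\ve .
\]
Lemma \ref{algebra}, with $g=g_1$ and $k=g_2$, now gives
\begin{equation}\label{closed}
0\leq\frac{\D(g_1,g_2)}{9n(n+1)}\leq\lambda-1+2\ve .
\end{equation}
Part (i) is the case $\lambda=1$. In part (ii) we have $\ve=0$, so $\lambda\geq1$. Exchanging the metrics gives $\lambda^{-1}\geq1$. Hence $\lambda=1$, and \eqref{closed} yields $g_1=g_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ball}]
Let $J_0$ be the complex structure of the ball quotient, and let $g_j$ be K\"ahler for $J_j$. Siu's theorem \cite{Siu80} states that a homotopy equivalence from a compact K\"ahler manifold to a compact ball quotient of complex dimension at least two is homotopic to a biholomorphic or antibiholomorphic map. So there are biholomorphisms $F_j:(X,\pm J_j)\to(X,J_0)$ homotopic to the identity.

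The metrics $(F_j)_*g_j$ are negatively curved, are K\"ahler for $J_0$, and have the same marked length spectrum. Their K\"ahler classes are proportional, because $h^{1,1}(X)=1$. By Theorem \ref{mls}(ii) they are equal, and we take $F=F_2^{-1}\circ F_1$.
\end{proof}

\end{document}
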